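\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf{1}}
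\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\scrit}{s_{\mathrm{crit}}}

\begin{document}

\title[Global well-posedness of 2-$d$ stochastic NLW]
{Global well-posedness of the two-dimensional\\ stochastic nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 60H15}
\keywords{stochastic nonlinear wave equation; global well-posedness; Wick ordering; Gibbs measure; energy flux}

\begin{abstract}
We study the Wick ordered defocusing wave equations on $\T^2$, forced by space-time white noise and without damping. For every odd power $k\ge3$, we prove almost sure global well-posedness for all initial data in $H^s\times H^{s-1}$ with $s>1-\frac1{k-1}$. For randomized data, the result holds at every subcritical regularity. For the cubic equation, we prove pathwise global well-posedness in the whole range $s>\frac14$ of the local theory.
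\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stochastic nonlinear wave equations}

Let $k\ge3$ be an odd integer and let $\xi$ be a space-time white noise on $\T^2\times\R_+$, where $\T^2=(\R/\Z)^2$. This paper concerns the long-time existence of real-valued solutions to the defocusing stochastic nonlinear wave equation (SNLW)
\begin{equation}\label{SNLW}
\begin{cases}
\dt^2u-\Delta u+\wick{u^k}=\xi\\
(u,\dt u)|_{t=0}=\phi\in\cH^s:=H^s(\T^2)\times H^{s-1}(\T^2).
\end{cases}
\end{equation}
The renormalized power $\wick{u^k}$, recalled below, was introduced by Gubinelli, Koch, and Oh \cite{GKO}. They proved local well-posedness for $s>\scrit$, and also for $s=\scrit$ when $k\ge5$, where
\[
\scrit=\tfrac14\quad(k=3),\qquad\qquad \scrit=1-\tfrac2{k-1}\quad(k\ge5).
\]

Much less is known globally in time. For $k=3$, Gubinelli, Koch, Oh, and Tolomeo \cite{GKOT} proved global well-posedness for $s>\frac45$, and Tolomeo \cite{To} extended their theorem to $\R^2$. For $k\ge5$, global solutions have been constructed for the unforced equation and for the damped equation, with data sampled from an invariant Gibbs measure \cite{OT,GKOT,ORT}. In \eqref{SNLW} nothing compensates for the energy supplied by the noise, and those arguments do not apply. The case $k\ge5$ is left open in \cite[Section 1.2]{GKOT}. To our knowledge, it has remained open even for $\phi=0$.

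\subsection{Renormalized SNLW}\label{SUB:ren}

Write $\Box=\dt^2-\Delta$ and $\vec v=(v,\dt v)$, and let $W$ be the cylindrical Wiener process on $L^2(\T^2)$ with $\dt W=\xi$. Frequencies $n$ range over $2\pi\Z^2$, and $K,L,M,N\geq1$ denote dyadic numbers. Let $\Pi_L$ be the orthogonal projection onto $\{|n|\le2\pi L\}$.

The stochastic convolution $\Psi$ is the solution of $\Box\Psi=\xi$ with zero data. Set $\sigma_L(t)=\E[(\Pi_L\Psi)(t,x)^2]$, and define Hermite polynomials by $e^{\theta x-\sigma\theta^2/2}=\sum_j\frac{\theta^j}{j!}H_j(x;\sigma)$ for $\sigma\in\R$. The Wick powers are $\wick{\Psi^\ell}=\lim_{L\to\infty}H_\ell(\Pi_L\Psi;\sigma_L)$. A solution of \eqref{SNLW} is a distribution $u=\Psi+v$, where
\begin{equation}\label{veq}
\Box v+\sum_{\ell=0}^k\binom k\ell\wick{\Psi^\ell}\,v^{k-\ell}=0,\qquad \vec v(0)=\phi .
\end{equation}

We use the following facts from \cite[Section 3]{GKO}. Let $0<s<1$. A pair $(q,r)$ with $2\leq r<\infty$ is $s$-admissible if $\frac1q+\frac2r=1-s$ and $\frac2q+\frac1r\le\frac12$. Let $(\tilde q',\tilde r')$ be $(1-s)$-admissible; in particular $\tilde q<2$. On bounded time intervals, the Strichartz estimate
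\begin{equation}\label{Str}
\|\vec v\|_{L^\infty_t\cH^s}+\|v\|_{L^q_tL^r_x}\les\|\vec v(0)\|_{\cH^s}+\|\Box v\|_{L^1_tH^{s-1}_x+L^{\tilde q}_tL^{\tilde r}_x}
\end{equation}
holds. For $\scrit<s<1$ and suitable such pairs, \eqref{veq} has a unique local solution with $\vec v\in C_t\cH^s$ and $v\in L^q_tL^r_x$, and its nonlinearity lies in $L^1_tH^{s-1}_x+L^{\tilde q}_tL^{\tilde r}_x$. The existence time depends only on $\|\phi\|_{\cH^s}$ and on the norms of the Wick powers in Lemma~\ref{LEM:Psi}\,(i) below. Finally, for $0<\kappa<1$,
\begin{equation}\label{prod}
\|fg\|_{H^{-\kappa}}\les\|f\|_{W^{-\kappa,\infty}}\|g\|_{H^\kappa},\qquad
\|g_1\cdots g_j\|_{H^\kappa}\les\prod_{i=1}^j\|g_i\|_{W^{\kappa,2j}}.
\end{equation}
We call the solution \emph{global} if it extends to all times in this class and $\vec v\in C(\R_+;\cH^{\min(s,1-\eps)})$ for every $\eps>0$. Uniqueness and continuous dependence are then inherited from the local theory.

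\subsection{Main results}

Given $\phi=(\phi_0,\phi_1)$, its randomization is the pair with Fourier coefficients $g_{j,n}\widehat{\phi_j}(n)$. Here the $g_{j,n}$ are standard Gaussian variables, independent of $\xi$, and mutually independent apart from the condition $g_{j,-n}=\overline{g_{j,n}}$.

\begin{theorem}\label{THM:1}
Let $k\ge3$ be odd and let $\phi\in\cH^s$.

\smallskip\noindent
\textup{(i)} If $s>1-\frac1{k-1}$, then the solution of \eqref{SNLW} is almost surely global.

\smallskip\noindent
\textup{(ii)} If $k\ge5$ and $s>\scrit$, then the solution of \eqref{SNLW} whose initial value is the randomization of $\phi$ is almost surely global.
\end{theorem}

Part (i) covers all data of finite energy, for every odd power. For the cubic equation, we close the gap between the local and the global theories.

\begin{theorem}\label{THM:2}
Let $k=3$ and $s>\frac14$. Almost surely, the solution of \eqref{SNLW} is global for every $\phi\in\cH^s$.
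\end{theorem}

The proof of Theorem \ref{THM:1} rests on the observation that the noise heats the system at a known rate. At time $t$, the high frequencies of $\Psi$ resemble a Gaussian free field at temperature $t/2$. We show that, up to a stopping time, the law of the solution is dominated by a large multiple of a Gibbs measure at this temperature. This bound gives enough control of the solution to show that the stopping time is unlikely to occur. Three effects have to be accounted for: the temperature starts from zero, the covariance of $\vec\Psi(t)$ differs from the thermal one by a perturbation that is not Hilbert--Schmidt, and the data may have infinite energy.

Transferring Gaussian tail bounds to a solution is the idea of Bourgain's invariant measure argument \cite{Bo94}. Our density bound (Lemma \ref{LEM:law}) is a version of the formula of Cruzeiro \cite{Cr}, see also \cite{AF}, and is close in spirit to Jarzynski's identity \cite{Ja}. Removing the singular part of the divergence by a modified energy is familiar from the study of quasi-invariant measures \cite{Tz}. We split the data into low and high frequencies as in \cite{Bo98}.

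The proof of Theorem \ref{THM:2} is deterministic. As in \cite{GKOT}, it combines an almost conserved energy \cite{CKSTT} with a Gronwall argument \cite{BT} that loses a logarithm. The new ingredient is that the flux of energy through light cones controls the low-frequency part of the solution as a \emph{weight} for free waves (Lemma \ref{LEM:W}). This yields bilinear estimates for the nonlinear solution on time intervals of fixed length. Long-time estimates were combined with the $I$-method by Dodson \cite{Do} for radial waves on $\R^3$. Su and Zhao \cite{SZ} recently did so for the nonradial cubic Schr\"odinger equation on $\R^3$, using an interaction identity, and suggested that an analogue should exist for waves. We also use frequency-dependent time scales, as in \cite{IKT}.

\begin{remark}
The natural conjecture is that the solution is global for all data for which it exists locally. Theorem \ref{THM:2} proves this for $k=3$. For $k\ge5$, we do not prove it. In the range $\scrit<s\le1-\frac1{k-1}$ we reach only the data whose free evolution does not concentrate, in the sense of Proposition \ref{PROP:main}, and the endpoint $s=\scrit$ is not treated. Also, the null set in Theorem \ref{THM:1} may depend on $\phi$.
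\end{remark}

\begin{remark}
The proof of Theorem \ref{THM:2} applies with all Wick powers set to zero. Thus the deterministic defocusing cubic wave equation on $\T^2$ is globally well-posed in $\cH^s$ for $s>\frac14$. The best earlier result known to us is that of Roy \cite{Roy}, for $s>\frac25$.
\end{remark}

\section{On the stochastic convolution}\label{SEC:2}

Let $P_{\le L}$ be the multiplier with symbol $\varphi(n/L)$, where $\varphi$ is smooth and radial, equals $1$ on $\{|n|\le1\}$, and is supported in $\{|n|\le2\}$. Set $P_L=P_{\le L}-P_{\le L/2}$, with the convention $P_{\le1/2}=0$. In Sections \ref{SEC:2} and \ref{SEC:3}, we abbreviate $f_L=\Pi_Lf$ for a function $f$ on $\T^2$.

\begin{lemma}\label{LEM:Psi}
Let $T,\eps>0$.

\smallskip\noindent
\textup{(i)} For $\ell\ge1$ and $p<\infty$, we have $H_\ell(\Psi_L;\sigma_L)\to\wick{\Psi^\ell}$ in $L^p(\Omega;C([0,T];W^{-\eps,\infty}))$.

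\smallskip\noindent
\textup{(ii)} Almost surely, $\sup_L(\log2L)^{-1}\|P_{\le L}\Psi\|_{L^\infty([0,T]\times\T^2)}<\infty$.
\end{lemma}

\begin{proof}
Part (i) is \cite[Proposition 2.1]{GKO}. The Gaussian field $P_{\le L}\Psi$ has variance $O(\log2L)$, and it is Lipschitz from $[0,T]\times\T^2$ to $L^2(\Omega)$ with constant $O(L)$. By Dudley's bound, its supremum has mean $O(\log2L)$. Borell's inequality and the Borel--Cantelli lemma give (ii).
\end{proof}

We also recall hypercontractivity \cite{Si}. If $\gamma$ is a Gaussian measure and $Q$ is a polynomial of degree at most $j$ with values in a Hilbert space, then
\begin{equation}\label{hyp}
\|Q\|_{L^p(\gamma)}\le C_j\,p^{j/2}\|Q\|_{L^2(\gamma)},\qquad p\ge2.
\end{equation}

Next we construct the measures with which the solution will be compared. Fix $0<t_0<1\le T$ and $2\le K\le M$. Implicit constants may depend on $k$, $t_0$, and $T$, but not on $K$ or $M$. We write $z=(X,Y)$ for a point of $\Pi_ML^2\times\Pi_ML^2$, and we expand it in a real orthonormal basis of trigonometric functions. Under the law of $\vec\Psi_M(t)$, the modes are independent centered Gaussian vectors in $\R^2$. At frequency $n$, their covariance $(C_{XX},C_{XY},C_{YY})$ is
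\begin{equation}\label{cov1}
\Big(\frac t{2|n|^2}-\frac{\sin2t|n|}{4|n|^3},\ \ \frac{\sin^2t|n|}{2|n|^2},\ \ \frac t2+\frac{\sin2t|n|}{4|n|}\Big),
\end{equation}
understood as a limit when $n=0$. For $0<t\le t_0$, let $\gamma_t$ be this law. For $t>t_0$, define $\gamma_t$ in the same way, except that for $|n|\le2\pi K$ the covariance is replaced by
\begin{equation}\label{cov2}
\Big(\frac t{2\jb n^2},\ \ \frac1{4\jb n^2},\ \ \frac t2+\frac1{8t\jb n^2}\Big).
\end{equation}
In these modes, $Y-\frac X{2t}$ is independent of $X$ and has variance $\frac t2$. We identify $\gamma_t$ with its density, write $\gamma_{t_0+}$ for the right limit at $t_0$, and set
\[
\beta(t)=\frac2t,\qquad m_t=\ind_{t>t_0}\Big(1+\frac1{4t^2}\Big)\Pi_K,\qquad \zeta_t=-\nabla_Y\log\gamma_t .
\]

\begin{lemma}\label{LEM:gauss}
\textup{(i)} On each of $(0,t_0]$ and $(t_0,T]$, the family $\gamma_t$ is propagated by
\[
dX=Y\,dt,\qquad dY=(\Delta-m_t)X\,dt+\Pi_M\,dW.
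\]

\noindent
\textup{(ii)} Under $\gamma_t$, the field $\zeta_t$ is independent of $X$. We have $\zeta_t=\beta Y+r_t$, where
\[
\E_{\gamma_t}|\widehat X(n)|^2\les\jb n^{-2},\qquad \E_{\gamma_t}|\widehat Y(n)|^2\les1,\qquad \E_{\gamma_t}|\widehat{r_t}(n)|^2\les t^{-4}\jb n^{-2}.
\]
For $t>t_0$, we have $\Pi_Kr_t=-t^{-2}X_K$.

\smallskip\noindent
\textup{(iii)} For $K\le L\le M$, the number $d(t)=\sigma_L(t)-\E_{\gamma_t}[X_L(x)^2]$ does not depend on $L$. For $t\ne t_0$, we have $|d|+|d'|+\sigma_K+|\sigma_K'|\les\log K$.

\smallskip\noindent
\textup{(iv)} $\|\log(\gamma_{t_0}/\gamma_{t_0+})\|_{L^2(\gamma_{t_0})}\les\log K$.
\end{lemma}

\begin{proof}
Both \eqref{cov1} and \eqref{cov2} solve
\[
C_{XX}'=2C_{XY},\qquad C_{XY}'=C_{YY}-\varpi C_{XX},\qquad C_{YY}'=1-2\varpi C_{XY},
\]
with $\varpi=|n|^2$ and $\varpi=\jb n^2+\frac1{4t^2}$ respectively. This proves (i).

In each mode, $\zeta_t=(C_{XX}Y-C_{XY}X)/\det C$, which is uncorrelated with $X$. For \eqref{cov2}, this equals $\beta Y-t^{-2}X$. For \eqref{cov1}, with $\alpha=t|n|$, it gives
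\[
r_t=\frac1t\,\frac{2\sin^2\alpha-\alpha\sin2\alpha}{\alpha^2-\sin^2\alpha}\,Y-\frac1{t^2}\,\frac{2\alpha^2\sin^2\alpha}{\alpha^2-\sin^2\alpha}\,X .
\]
The two coefficients are $O(t^{-1}\jb\alpha^{-1})$ and $O(t^{-2})$, and (ii) follows. Part (iii) holds since $C_{XX}$ and $C_{XY}$ are $O(\jb n^{-2})$ in both cases.

Finally, after $X$ is multiplied by $\jb n$, both covariance matrices at time $t_0$ are positive definite and equal to $\frac{t_0}2\mathrm{Id}+O(\jb n^{-1})$. Hence the logarithm of the ratio of the two densities in this mode has mean and variance $O(\jb n^{-2})$. Summing over $|n|\le2\pi K$ gives (iv).
\end{proof}

From now on, Wick products of $X$, $Y$, $r_t$, and $\zeta_t$ are taken with respect to $\gamma_t$. For one such field $Z$, for $1\le j\le k+1$, and for $K\le L<M$, set
\[
\cW_L^j(f,Z)=\int_{\T^2}f\,\big(\wick{X_{2L}^{j-1}Z_{2L}}-\wick{X_L^{j-1}Z_L}\big)\,dx .
\]

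\begin{lemma}\label{LEM:chaos}
For $0<t\le T$ and $\kappa>0$, we have
\begin{align*}
\|\cW_L^j(f,X)\|_{L^2(\gamma_t)}+\|\cW_L^j(f,r_t)\|_{L^2(\gamma_t)}&\les t^{-2}L^{-1}(\log L)^k\|f\|_{L^2},\\
\|\cW_L^j(f,Y)\|_{L^2(\gamma_t)}&\les(\log L)^k\|f\|_{L^2},\\
\|f\,\wick{X^j}\|_{L^2(\gamma_t;H^{-\kappa})}&\les_\kappa\|f\|_{L^2}.
\end{align*}
\end{lemma}

\begin{proof}
By Wick's theorem, the second moment of $\cW^j_L(f,Z)$ is at most
\[
j!\sum_{2\pi L<\max|n_i|\le4\pi L}|\widehat f(n_1+\dots+n_j)|^2\,\E|\widehat Z(n_j)|^2\prod_{i<j}\E|\widehat X(n_i)|^2 .
\]
If $Z=X$ or $r_t$, we use $|\widehat f|^2$ to sum over the largest frequency, which gains $L^{-2}$. If $Z=Y$, we use it to sum over $n_j$. Each remaining sum costs $\log L$. The last estimate follows in the same way from
\[
\sup_{n_0}\sum_{n_1,\dots,n_j}\jb{n_0+\dots+n_j}^{-2\kappa}\prod_{i=1}^j\jb{n_i}^{-2}<\infty,
\]
which is obtained by iterating $\sum_{n'}\jb{n+n'}^{-2\kappa}\jb{n'}^{-2}\les\jb n^{-\kappa}$ for small $\kappa$.
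\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:3}

\subsection{A criterion for global existence}

Let $w$ be the free wave with data $\phi$.

\begin{proposition}\label{PROP:main}
Let $k\ge3$ be odd, $\scrit<s<1$, and $\phi\in\cH^s$. Suppose that there are $q>2k$, $\kappa>0$, $2\le p<\infty$, and $b>0$ such that, on every bounded time interval,
\begin{equation}\label{H}
\|w_{2L}-w_L\|_{L^q_{t,x}}\les L^{-2\kappa},\qquad \|w_{2L}-w_L\|_{L^2_tL^p_x}\les L^{-b},
\end{equation}
and such that
\begin{equation}\label{H2}
(1-s)\lambda<b,\qquad\text{where }\ \lambda=(k-1)\big(\tfrac12+\tfrac1p\big)-1 .
\end{equation}
Then the solution of \eqref{SNLW} is almost surely global.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:1}]
We may assume $s<1$. In case (i), we have $s>1-\frac3{2k}$, so $s>1-\frac3q$ for some $q>2k$. Since $(q,q)$ is $(1-\frac3q)$-admissible, \eqref{Str} gives the first bound in \eqref{H}. The second holds with $p=2$ and $b=s$. Then \eqref{H2} reads $(1-s)(k-2)<s$, which is our assumption.

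In case (ii), the free wave with randomized data satisfies $\E\|w_{2L}-w_L\|_{L^p_{t,x}}^p\les L^{-sp}$ for all $2\le p<\infty$. Hence \eqref{H} holds almost surely for all finite $p,q$ and all $b,2\kappa<s$. As $p\to\infty$ and $b\to s$, condition \eqref{H2} becomes $(1-s)\frac{k-3}2<s$, that is, $s>1-\frac2{k-1}$. We conclude by Fubini's theorem.
\end{proof}

We turn to the proof of Proposition \ref{PROP:main}. We may decrease $\kappa$ at will, and we assume $\kappa\le\min(\frac1{2k},1-s)$. Write $v=w+\tilde v$. We also consider the Galerkin approximation $u^M=\Psi_M+w_M+\tilde v^M$, which solves
\begin{equation}\label{Gal}
\Box u^M+\Pi_MH_k(u^M;\sigma_M)=\Pi_M\xi,\qquad \vec u^M(0)=\Pi_M\phi .
\end{equation}
This finite-dimensional equation has global solutions, by It\^o's formula for its energy and Gronwall's inequality.

\begin{lemma}\label{LEM:loc}
Almost surely, there is a maximal solution with $(\tilde v,\dt\tilde v)\in C([0,T^*);\cH^{1-\kappa})$, and its norm is unbounded if $T^*<\infty$. Along a deterministic subsequence, almost surely, $\tilde v^M\to\tilde v$ in this norm on compact subintervals of $[0,T^*)$. Moreover, for each $\eta>0$ there is $t_0\in(0,1)$ such that, for all $M$,
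\begin{equation}\label{t0}
\PP\Big(\sup_{t\le t_0}\|(\tilde v^M,\dt\tilde v^M)(t)\|_{\cH^{1-\kappa}}\ge1\Big)\le\eta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{H} and Bernstein's inequality, $w_M\to w$ in $L^{2k}_tW^{\kappa,2k}_x$. By \eqref{prod} and the embedding $H^{1-\kappa}\subset W^{\kappa,2k}$, on a bounded interval $J$ we have
\[
\|\wick{\Psi^\ell}(w+\tilde v)^{k-\ell}\|_{L^1_JH^{-\kappa}}\les|J|^{\frac12}\|\wick{\Psi^\ell}\|_{L^\infty_JW^{-\kappa,\infty}}\big(1+\|w\|_{L^{2k}_JW^{\kappa,2k}}+\|\tilde v\|_{L^\infty_JH^{1-\kappa}}\big)^{k},
\]
together with the corresponding bound for differences. The Duhamel operator maps $L^1_JH^{-\kappa}$ to $C_J\cH^{1-\kappa}$. The projections $\Pi_M$ are contractions on $H^{-\kappa}$ and converge strongly to the identity. All claims now follow from the contraction principle and Lemma \ref{LEM:Psi}\,(i).
\end{proof}

By \eqref{Str}, the function $w+\tilde v$ belongs to the uniqueness class of Subsection \ref{SUB:ren}. It therefore suffices to prove that $T^*=\infty$ almost surely.

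\subsection{A bound on the weighted law}

The next lemma uses the fact that the force in a wave equation depends on the position but not on the velocity.

\begin{lemma}\label{LEM:law}
Let $G_t(X),h_t(X)\in\Pi_ML^2$ be polynomials in $X$, with coefficients continuous in $t\in[t_1,t_2]$. Let $z_t=(X_t,Y_t)$ be a non-exploding solution of
\[
dX=Y\,dt,\qquad dY=\big((\Delta-m_t)X-G_t(X)-h_t(X)\big)dt+\Pi_M\,dW .
\]
Assume one of the following.
\begin{itemize}
\item[(a)] $[t_1,t_2]=[0,t_0]$, $z_0=0$, $\Theta=1$, and $G_t=0$ for $t$ near $0$.
\item[(b)] $[t_1,t_2]=[t_0,T]$, and $\Theta\ge0$ is measurable at time $t_0$ and satisfies $\E[\Theta\,\Phi(z_{t_0})]\le\int\Phi\,d\gamma_{t_0+}$ for all Borel $\Phi\ge0$.
\end{itemize}
Then, for $t_1<t\le t_2$ and all Borel $\Phi\ge0$,
\[
\E\bigg[\Theta\,\Phi(z_t)\exp\bigg(\int_{t_1}^t\Big(\jb{G,\zeta}-\tfrac12\|h\|_{L^2}^2\Big)dt'+\int_{t_1}^t\jb{h,dW}\bigg)\bigg]\le\int\Phi\,d\gamma_t .
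\]
\end{lemma}

\begin{proof}
If we cut off $G$ and $h$ outside a large ball, the solution is unchanged on the event that it stays in this ball. By monotone convergence, we may therefore assume that $G$ and $h$ are bounded and Lipschitz in $X$. By Girsanov's theorem, we may then assume $h=0$. In case (a), the law of $z_t$ is $\gamma_t$ for small $t$, so we may start from a positive time.

Take a partition $(t^i)$ of the time interval with mesh $\delta$. Approximate $z$ by the process that follows the linear equation of Lemma \ref{LEM:gauss}\,(i) between partition points, and that at time $t^i$ jumps by the map $\mathcal K_i(X,Y)=(X,Y-\delta G_{t^i}(X))$. At each jump, multiply the weight $\Theta$ by
\[
\frac{\gamma_{t^i}(\mathcal K_iz)}{\gamma_{t^i}(z)}=\exp\big(\delta\jb{G_{t^i}(X),\zeta_{t^i}(z)}+O(\delta^2)\big),
\]
using $\gamma_{t_0+}$ if $t^i=t_0$. The map $\mathcal K_i$ preserves Lebesgue measure. Hence, if the weighted law is at most $\gamma_{t^i}$ before the jump, it is so after the jump. The linear evolution then gives the bound $\gamma_{t^{i+1}}$ at the next point.

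As $\delta\to0$, the approximations converge to $z$ uniformly in time, almost surely, and the Riemann sums in the weight converge. Fatou's lemma gives the claim for continuous $\Phi\geq0$, and hence for all Borel $\Phi\geq0$.
\end{proof}

\subsection{Decomposition of the force}

Fix $T\ge1$ and $\eta>0$, and take $t_0$ from \eqref{t0}. By \eqref{H2}, we can fix $a>1-s$ with $a\lambda<b$. Let $N$ be large, and set
\[
B=N^{2a},\qquad K=N^A,
\]
where the integer $A\geq1$ will be chosen later. All estimates below are uniform in $M\ge K$, and $o(\cdot)$ refers to $N\to\infty$.

Let $\chi(t)$ be smooth, equal to $0$ near $t=0$, and equal to $1$ for $t\ge t_0$. Put
\[
\bar w=w-\chi w_N,\qquad f_0=\Box(\chi w_N),\qquad X=u^M-\bar w_M=\Psi_M+\tilde v^M+\chi w_N .
\]
Then $f_0=0$ for $t\ge t_0$, and $\|f_0\|_{L^2_{t,x}}^2\les N^{2-2s}$. With $F_L=\Pi_LH_k(X_L+\bar w_L;\sigma_L)$, equation \eqref{Gal} becomes
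\[
dX=Y\,dt,\qquad dY=(\Delta X-F_M+f_0)\,dt+\Pi_M\,dW,\qquad z_0=0 .
\]

We split the force into a gradient, which enters the Gibbs weight, and a remainder, which is removed by Girsanov's theorem. Let $\theta>0$ be small, and let $L'$ be the largest dyadic number not exceeding $L^\theta$. Let $\rho_L(t)=\rho(L^\theta t)$, where $\rho$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. For $K\le L<M$, define
\begin{align*}
V&=\frac1{k+1}\int_{\T^2}H_{k+1}(X_K;\sigma_K)\,dx,\\
R_L&=\frac{\rho_L}{k+1}\int_{\T^2}\Big(H_{k+1}(X_{2L}+\bar w_{L'};\sigma_{2L})-H_{k+1}(X_L+\bar w_{L'};\sigma_L)\Big)dx ,
\end{align*}
and $R=\sum_LR_L$. With $\nabla$ denoting the $L^2$-gradient in $X$, set
\[
h_L=F_{2L}-F_L-\nabla R_L,\qquad
h_{\rm lo}=\begin{cases}F_K-f_0,&t\le t_0,\\ F_K-\nabla V-m_tX,&t>t_0.\end{cases}
\]
Then $F_M-f_0=m_tX+G+h$, where
\[
G=\nabla R+\ind_{t>t_0}\nabla V,\qquad h=h_{\rm lo}+\sum_Lh_L .
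\]
Note that $G$ vanishes for $t\le M^{-\theta}$.

Let $D=\dt+Y\cdot\nabla$, which is the derivative along trajectories of a function of $(t,X)$. Define
\[
g_L=D(\beta R_L)-\jb{\nabla R_L,\zeta},\qquad g_{\rm lo}=\ind_{t>t_0}\big(D(\beta V)-\jb{\nabla V,\zeta}\big),\qquad g=g_{\rm lo}+\sum_Lg_L .
\]
For $t>t_0$, Lemma \ref{LEM:gauss}\,(ii) gives $g_{\rm lo}=\dt(\beta V)+t^{-2}\jb{H_k(X_K;\sigma_K),X_K}$. By Lemma~\ref{LEM:gauss}\,(iii) and Young's inequality, there are $c_0,C_0>0$, depending only on $k,t_0,T$, such that for $t>t_0$
\begin{equation}\label{Vbd}
\beta V\ge c_0\|X_K\|_{L^{k+1}}^{k+1}-C_0(\log K)^k,\qquad
|\beta V|+|g_{\rm lo}|\le C_0\big(\|X_K\|_{L^{k+1}}^{k+1}+(\log K)^k\big).
\end{equation}

\begin{lemma}\label{LEM:high}
There are $\theta,c>0$, independent of $N$ and $A$, such that for $K\le L<M$ and $t\ne t_0$,
\begin{gather*}
\|\beta R_L\|_{L^2(\gamma_t)}+\|g_L\|_{L^2(\gamma_t)}\les L^{-\frac12},\qquad \|D(\beta R_L)\|_{L^2(\gamma_t)}\les L^{\frac14},\\
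\int_0^T\|h_L\|^2_{L^2(\gamma_t;L^2)}\,dt\les L^{-c}.
\end{gather*}
\end{lemma}

\begin{proof}
The generating function of the Hermite polynomials and Lemma \ref{LEM:gauss}\,(iii) give
\[
R_L=\sum_{j=1}^{k+1}\cW_L^j(f_j,X),\qquad f_j=\frac{\rho_L}{k+1}\binom{k+1}jH_{k+1-j}(\bar w_{L'};d).
\]
The term $j=0$ cancels in the difference. Since $\frac d{dt}\E_{\gamma_t}[X_L^2]=2\E_{\gamma_t}[X_LY_L]$, we have $D\wick{X_L^j}=j\,\wick{X_L^{j-1}Y_L}$. Since $\zeta$ is independent of $X$, we have $\wick{X_L^{j-1}}\,\zeta_L=\wick{X_L^{j-1}\zeta_L}$. Therefore
\begin{align*}
D(\beta R_L)&=\sum_j\Big(\cW_L^j(\dt(\beta f_j),X)+j\beta\,\cW_L^j(f_j,Y)\Big),\\
g_L&=\sum_j\Big(\cW_L^j(\dt(\beta f_j),X)-j\,\cW_L^j(f_j,r_t)\Big).
\end{align*}
The terms containing $Y$ have cancelled in $g_L$. On the support of $\rho_L$ we have $t^{-1}\le L^\theta$, and Bernstein's inequality gives $\|f_j\|_{L^\infty}+\|\dt f_j\|_{L^\infty}\les L^{C\theta}$ with $C=C(k)$. For small $\theta$, the first two estimates follow from Lemma \ref{LEM:chaos}.

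Next, $h_L$ is the sum of $(1-\rho_L)(F_{2L}-F_L)$ and of the errors made in $\rho_L(F_{2L}-F_L)$ when $\bar w_{2L}$ and $\bar w_L$ are replaced by $\bar w_{L'}$. We use
\begin{equation}\label{Hdiff}
|H_k(x+y;\sigma)-H_k(x+y';\sigma)|\les|y-y'|\big(|x|+|y|+|y'|+\sqrt\sigma\big)^{k-1}.
\end{equation}
Under $\gamma_t$, the variable $X_L(x)$ has variance $O(\log L)$. By \eqref{H}, the functions $\bar w_L$ are bounded in $L^q_{t,x}$, and $\|\bar w_L-\bar w_{L'}\|_{L^q_{t,x}}\les L^{-2\kappa\theta}$. H\"older's inequality now yields
\[
\Big(\int_0^T\|h_L\|^2_{L^2(\gamma_t;L^2)}dt\Big)^{\frac12}\les(\log L)^k\big(L^{-\theta(\frac12-\frac kq)}+L^{-2\kappa\theta}\big).\qedhere
\]
\end{proof}

\subsection{Global existence}

We now evaluate all these quantities along the solution. Set
\[
\cM_t=\int_0^t\jb{h,dW},\qquad \cJ=\log\frac{\gamma_{t_0}}{\gamma_{t_0+}}(z_{t_0})+\beta V|_{t=t_0},
\]
and
\[
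\cC_t=\sup_{t'\le t}\big(|\beta R|+|\cM|\big)(t')+\int_0^t\big(|g|+\|h\|_{L^2}^2\big)dt'+\ind_{t>t_0}|\cJ| .
\]
Apply Lemma \ref{LEM:law} on $[0,t_0]$. Then apply it on $[t_0,T]$, taking for $\Theta$ the weight accumulated up to time $t_0$, multiplied by $(\gamma_{t_0+}/\gamma_{t_0})(z_{t_0})$. Since $\jb{G,\zeta}=D(\beta R)+\ind_{t>t_0}D(\beta V)-g$, we obtain
\begin{equation}\label{law}
\E\big[\Phi(z_t)\exp\big(\ind_{t>t_0}\beta V-\cC_t\big)\big]\le\int\Phi\,d\gamma_t,\qquad 0<t\le T .
\end{equation}

Let $C_1=1+2C_0/c_0$ and $B_0=B/(\log N)^2$, and define
\[
B_t=B_0\quad(t\le t_0),\qquad\qquad B_t=Be^{2C_1t}\quad(t>t_0).
\]
Let $\tau$ be the infimum of the times $t\le T$ such that either $\cC_t\ge B_t$, or $t\le t_0$ and $\|(\tilde v^M,\dt\tilde v^M)(t)\|_{\cH^{1-\kappa}}\ge1$. If there is no such time, let $\tau=T$. By left continuity, $\cC_t\le B_t$ on $\{t\le\tau\}$. Thus \eqref{law} and \eqref{Vbd} give, for large $N$,
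\begin{equation}\label{dom}
\E\Big[\ind_{t\le\tau}\,\Phi(z_t)\exp\big(\ind_{t>t_0}c_0\|X_K\|_{L^{k+1}}^{k+1}\big)\Big]\le e^{2B_t}\int\Phi\,d\gamma_t .
\end{equation}

We draw three consequences, for any fixed $1\le r<\infty$. First, let $Q$ be a polynomial of degree at most $j$ with values in a Hilbert space. Taking $\Phi=|Q|^{B_t}$ and using \eqref{hyp}, we get
\begin{equation}\label{tr1}
\|\ind_{t\le\tau}Q(z_t)\|_{L^r(\Omega)}\les B_t^{j/2}\|Q\|_{L^2(\gamma_t)} .
\end{equation}
Second, take $\Phi=\|X_K\|_{L^{B_t}}^{B_t}$. Since $B_t\ge\log K$, Bernstein's inequality gives $\|X_K\|_{L^\infty}\les\|X_K\|_{L^{B_t}}$, and so
\begin{equation}\label{tr2}
\big\|\ind_{t\le\tau}\|X_K\|_{L^\infty}\big\|_{L^r(\Omega)}\les(B\log K)^{\frac12}.
\end{equation}
Third, taking $\Phi=1$, we have for $t>t_0$
\begin{equation}\label{tr3}
\big\|\ind_{t\le\tau}\big(c_0\|X_K\|_{L^{k+1}}^{k+1}-2B_t\big)_+\big\|_{L^r(\Omega)}\les1 .
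\end{equation}
We use these bounds to estimate the terms of $\cC$ up to time $\tau$.

\smallskip\noindent
\emph{High frequencies.} We have $\sup_{t\le\tau}|\beta R_L|^2\le2\int_0^\tau|\beta R_L||D(\beta R_L)|\,dt$. By Lemma \ref{LEM:high} and \eqref{tr1}, there are $C,c'>0$, independent of $A$, such that
\begin{equation}\label{c1}
\E\bigg[\sup_{t\le\tau}|\beta R|+\int_0^\tau\Big(\sum_L|g_L|+\Big\|\sum_Lh_L\Big\|_{L^2}^2\Big)dt\bigg]\les B^CK^{-c'}\le1 .
\end{equation}
The last inequality fixes our choice of $A$.

\smallskip\noindent
\emph{Low frequencies, $t\le t_0$.} Here $F_K=\Pi_KH_k(\Psi_K+w_K+\tilde v^M_K;\sigma_K)$. Before time $\tau$, the function $\tilde v_K^M$ is bounded in $H^{1-\kappa}\subset L^{2k}$. Hence
\begin{equation}\label{c2}
\E\int_0^{\tau\wedge t_0}\|h_{\rm lo}\|_{L^2}^2\,dt\les(\log K)^k+N^{2-2s}=o(B_0).
\end{equation}

\smallskip\noindent
\emph{The time $t_0$.} By Sobolev's inequality and $s>1-\frac2{k-1}$,
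\[
\|w_N(t_0)\|_{L^{k+1}}^{k+1}\les1+N^{k-1-(k+1)s}\les N^{2-2s}.
\]
We estimate $\beta V$ by \eqref{Vbd} with $X_K=\Psi_K+\tilde v^M_K+w_N$. We estimate the quadratic polynomial $\log(\gamma_{t_0}/\gamma_{t_0+})$ by \eqref{tr1} and Lemma \ref{LEM:gauss}\,(iv). This gives
\begin{equation}\label{c3}
\E\big[\ind_{\tau\ge t_0}|\cJ|\big]\les(\log K)^k+N^{2-2s}+B_0\log K=o(B).
\end{equation}

\smallskip\noindent
\emph{Low frequencies, $t>t_0$.} Now $\bar w_K=w_K-w_N$, so $\|\bar w_K\|_{L^2_tL^p_x}\les N^{-b}$. Let $\nu=1-\frac2p$. By \eqref{Hdiff} and H\"older's inequality,
\[
\|h_{\rm lo}\|_{L^2}^2\les\|\bar w_K\|_{L^p}^2\Big(\|X_K\|_{L^{k+1}}^{(k+1)\nu}\|X_K\|_{L^\infty}^{2k-2-(k+1)\nu}+\sigma_K^{k-1}\Big)+\|\bar w_K\|_{L^{2k}}^{2k}+\|X_K\|_{L^2}^2 .
\]
Observe that $\nu+k-1-\frac{(k+1)\nu}2=\lambda+1$. Thus \eqref{tr2} and \eqref{tr3} give
\begin{equation}\label{c4}
\E\int_{\tau\wedge t_0}^\tau\|h_{\rm lo}\|_{L^2}^2\,dt\les N^{-2b}B^{\lambda+1}(\log K)^k+B^{\frac2{k+1}}=o(B),
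\end{equation}
where we used $a\lambda<b$. Moreover, \eqref{Vbd} and \eqref{tr3} give
\begin{equation}\label{c5}
\E\int_{\tau\wedge t_0}^\tau\big(|g_{\rm lo}|-C_1B_t\big)_+dt\les1,\qquad\text{while}\qquad C_1\int_{t_0}^tB_{t'}\,dt'\le\tfrac12B_t .
\end{equation}

\smallskip
Doob's inequality bounds $\sup|\cM|$ in terms of $\int\|h\|_{L^2}^2dt$. From \eqref{c1} and \eqref{c2}, we get $\E[\cC_{\tau\wedge t_0}]=o(B_0)$. From \eqref{c1}--\eqref{c5}, we get
\[
\cC_{\tau+}\le\tfrac12B_{\tau+}+\mathcal D\quad\text{on }\{t_0\le\tau<T\},\qquad\text{with }\mathcal D\geq0\text{ and }\E[\mathcal D]=o(B).
\]
If $\tau<T$, then either the event in \eqref{t0} occurs, or $\cC_{\tau\wedge t_0}\ge B_0$, or $\mathcal D\ge\frac12B$. By Markov's inequality, we can therefore fix $N$ so that
\[
\PP(\tau<T)\le2\eta\qquad\text{for all }M\ge K .
\]

Finally, $F_M=\Pi_M\sum_j\binom kjH_{k-j}(\bar w_M;d)\,\wick{X^j}$. By Lemma \ref{LEM:chaos}, \eqref{H}, and \eqref{tr1},
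\[
\E\int_0^\tau\|F_M\|_{H^{-\kappa}}\,dt\le C(N),
\]
uniformly in $M$. Since $\Box\tilde v^M=-F_M$ with zero data, there is $C_\eta<\infty$ such that
\[
\PP\Big(\sup_{t\le T}\|(\tilde v^M,\dt\tilde v^M)(t)\|_{\cH^{1-\kappa}}\le C_\eta\Big)\ge1-3\eta\qquad\text{for all }M\ge K.
\]
With probability at least $1-3\eta$, this bound holds for infinitely many $M$ in the subsequence of Lemma \ref{LEM:loc}. On that event it passes to $\tilde v$ on $[0,T]\cap[0,T^*)$, and so $T^*>T$. As $T$ and $\eta$ are arbitrary, Proposition \ref{PROP:main} follows.\qed

\section{Proof of Theorem \ref{THM:2}}\label{SEC:4}

In this section, subscripts refer to the smooth projections: $g_M=P_Mg$ and $g_{\le M}=P_{\le M}g$. We regard functions on $\T^2$ as periodic functions on $\R^2$. The letter $J$ denotes a subinterval of $[0,1]$, and $L^2_J=L^2(J\times\T^2)$.

\subsection{Weighted estimates for free waves}

We use three norms:
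\begin{align*}
\|a\|_{\cF(J)}^4&=\sup_{x_0\in\R^2,\ \rho\in\R,\ \pm}\ \jb\rho^{-2}\int_J\int_{|x-x_0|=\rho\pm t}|a|^4\,d\ell\,dt,\\
\|a\|_{W_M(J)}&=\sup\big\{\|a\,e^{it|\nabla|}f\|_{L^2_J}:\ \|f\|_{L^2}\le1,\ \operatorname{supp}\widehat f\subset\{|n|\le2M\}\big\},\\
\|g\|_{S_M(J)}&=\|g\|_{L^\infty_JL^2}+\sup\big\{\|ag\|_{L^2_J}:\ \|a\|_{W_M(J)}\le1\big\}.
\end{align*}
Here $d\ell$ is arc length, and a circle of negative radius is empty. These norms are increasing in $J$ and subadditive when $J$ is split. They are invariant under spatial translations, so $P_{\le L}$ is bounded on each of them. We have
\begin{equation}\label{WS}
\|ag\|_{L^2_J}\le\|a\|_{W_M(J)}\|g\|_{S_M(J)},\qquad \|a\|_{L^2_J}\le\|a\|_{W_M(J)} .
\end{equation}

\begin{lemma}\label{LEM:W}
\textup{(i)} $\|a\|_{W_M(J)}\les(M|J|)^{\frac18}\|a\|_{\cF(J)}$.

\smallskip\noindent
\textup{(ii)} $\|a\|_{W_M(J)}\les(M|J|)^{\frac14}M^{\frac12}\|a\|_{L^\infty_JL^2}$. If $a$ has spatial frequencies $O(L)$, then the factor $M^{\frac12}$ can be replaced by $L^{\frac12}$.
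\end{lemma}

\begin{proof}
The right-hand sides grow like a power of $M$, so it suffices to estimate $a\,e^{it|\nabla|}P_M$. The case $M=1$ involves only constant functions and is immediate. Let $M\ge2$. By $TT^*$, we need to bound $|a|\,\mathcal T\,|a|$ on $L^2_J$, where $\mathcal T$ is convolution on $\R\times\R^2$ with the kernel of $e^{it|\nabla|}P_M^2$. By stationary phase, this kernel satisfies
\[
|\mathcal K(t,x)|\les M^2\jb{Mt}^{-\frac12}\jb{M(|x|-|t|)}^{-10}.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{Schur}
\big\||a|\,\mathcal T\,|a|\big\|_{L^2_J\to L^2_J}\le\sup_{t'\in J,\,x'}\int_J\int_{\R^2}|\mathcal K(t-t',x-x')|\,|a(t,x)|^2\,dx\,dt .
\end{equation}

The periodization of $|\mathcal K(t,\cdot)|$ is $O(M^2\jb{Mt}^{-1/2})$, which gives the first claim in (ii). If $a$ has frequencies $O(L)$, then $|a|^2\les L^2\jb{L\,\cdot}^{-10}*|a|^2$. Hence the integral of $|a|^2$ over a circle of radius $r$ is $O(\jb r^2L\|a\|_{L^2}^2)$. Using polar coordinates in \eqref{Schur}, we obtain the second claim.

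For (i), let $\mathcal T_R$ be the part of $\mathcal T$ with $R/2<|t-t'|\le R$. By unitarity, $\|\mathcal T_R\|\les R$. By \eqref{Schur} with $|a|^2$ in place of $|a|$, and polar coordinates,
\[
\big\||a|^2\,\mathcal T_R\,|a|^2\big\|\les M(MR)^{-\frac12}\|a\|_{\cF(J)}^4 .
\]
Stein's interpolation theorem for the family $|a|^{2z}\mathcal T_R|a|^{2z}$ gives $\||a|\mathcal T_R|a|\|\les(MR)^{\frac14}\|a\|_{\cF(J)}^2$. We sum over $R=2^{-j}|J|$, $j\ge0$.
\end{proof}

For a function $v$, we write
\[
[v]_{M,J}=\|Mv_M\|_{S_M(J)}+\|\dt v_M\|_{S_M(J)},\qquad d_M(t)=\|Mv_M(t)\|_{L^2}+\|\dt v_M(t)\|_{L^2}.
\]
Since $v_1$ is constant in space, \eqref{WS} gives $[v]_{1,J}\les\sup_Jd_1$.

\begin{lemma}\label{LEM:lin}
Let $M\ge2$, and suppose that $P_M\Box v=P_M(F+\sum_jb_jh_j)$ on $J$. Then
\[
[v]_{M,J}\les d_M(\inf J)+\|P_MF\|_{L^1_JL^2}+\log M\sum_j\|b_j\|_{W_M(J)}\|h_j\|_{L^2_J}.
\]
\end{lemma}

\begin{proof}
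The contributions of the data and of $F$ are bounded by the definition of $S_M$ and Minkowski's inequality. It remains to consider
\[
\int_{t'\in J,\ t'<t}e^{\pm i(t-t')|\nabla|}m(\nabla)(bh)(t')\,dt',
\]
where $m$ is bounded and supported in $\{|n|\le2M\}$. The $L^\infty_JL^2$-bound follows by duality.

Now multiply by a weight $a$. If the region $\{t'<t\}$ is replaced by a rectangle, the resulting operator acting on $h$ has norm $O(\|a\|_{W_M}\|b\|_{W_M})$ on $L^2_J$. Split $J$ into $2^j=M^4$ consecutive intervals on which $a$ has equal $L^2$-norms. Outside the diagonal squares, repeated bisection divides $\{t'<t\}$ into $j$ families of rectangles. Within each family, the rectangles have disjoint projections on both axes, so each family contributes $O(\|a\|_{W_M}\|b\|_{W_M})$. The kernel of $e^{it|\nabla|}m(\nabla)$ is $O(M^2)$. Hence the diagonal squares contribute an operator of Hilbert--Schmidt norm $O(M^22^{-j/2}\|a\|_{L^2_J}\|b\|_{L^2_J})$, which is acceptable by \eqref{WS}.
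\end{proof}

\subsection{The a priori estimate}

Fix $T$ and a realization of the noise for which the bounds of Lemma \ref{LEM:Psi} hold. Equation \eqref{veq} reads
\[
\Box v+v^3+\cN=0,\qquad \cN=3v^2\Psi+3v\,\wick{\Psi^2}+\wick{\Psi^3}.
\]

\begin{proposition}\label{PROP:ap}
Let $\frac14<s\le\frac12$. There is $\tau_0\in(0,1]$, depending only on $s$, $T$, and the noise, with the following property. If $v$ is a solution in $\cH^s$ on $[t_1,t_2)\subset[0,T]$ and $t_2-t_1\le\tau_0$, then $\sup_{[t_1,t_2)}\|\vec v\|_{\cH^s}<\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:2}]
For $s\le\frac12$, Proposition \ref{PROP:ap} and the local theory rule out a finite maximal time. Let $s>\frac12$. The solution is global in $\cH^{1/2}$, and it lies locally in $L^6_{t,x}$ by \eqref{Str}. By interpolation, it lies locally in $L^4_tW^{\eps,4}_x$ for small $\eps>0$. By \eqref{prod}, the nonlinearity lies locally in $L^1_tH^{-\eps}_x$. Hence $\vec v\in C(\R_+;\cH^{\min(s,1-\eps)})$.
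\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:ap}]
Translate time so that $t_1=0$. Define $\delta$ and $\sigma$ by
\[
s=\tfrac14+3\delta,\qquad \sigma=\tfrac14+2\delta .
\]
Let $N$ be large, depending on $\|\vec v(0)\|_{\cH^s}$ and on the noise. Set
\[
y=v_{\le N},\qquad \cE(t)=1+\int_{\T^2}\Big(\tfrac12(\dt y)^2+\tfrac12|\nabla y|^2+\tfrac14y^4\Big)dx .
\]
By Sobolev's inequality, $\cE(0)\les N^{2-2s}$. Put $\bar M=\max(M,N)$ and $R_M=(M/\bar M)^3$. For a compact interval $I=[0,t']\subset[0,t_2)$, define
\[
\cQ(I)=\sup_M\ \sup_{J\subset I,\ |J|\le R_M}\bar M^{\sigma-1}[v]_{M,J}+N^{-\frac{1-\sigma}2}\|y\|_{\cF(I)} .
\]
In Steps 1--4, we assume $\cQ(I)\le1$ and prove that
\begin{equation}\label{improve}
\cQ(I)\le N^{-\delta/5}.
\end{equation}

\smallskip\noindent
\emph{Step 1: Bilinear bounds.} The assumption gives $\|v_K\|_{L^\infty_IL^2}\les K^{-\sigma}$ for $K\gtrsim N$. Let $J\subset I$ with $|J|\les R_M$, and let $L\les\bar M$. Write $v_{\le L}=P_{\le L}(y+\sum_{K>N}v_K)$. We apply Lemma \ref{LEM:W}\,(i) to $y$ and Lemma \ref{LEM:W}\,(ii) to each $v_K$. Since $MR_M=M^4\bar M^{-3}$, we find
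\begin{equation}\label{b1}
\|v_{\le L}\|_{W_M(J)}\les(MR_M)^{\frac18}N^{\frac38-\delta}+(MR_M)^{\frac14}\bar M^{\frac14-2\delta}\les M^{\frac12}\bar M^{-\delta}.
\end{equation}
By \eqref{WS},
\begin{equation}\label{b2}
M\|v_{\le L}v_M\|_{L^2_J}+\|v_{\le L}\dt v_M\|_{L^2_J}\les M^{\frac12}\bar M^{1-\sigma-\delta}.
\end{equation}
When $M\gtrsim N$, we may take $J=I$.

Next, let $a$ be arbitrary and $M\les N$. Divide $I$ into at most $R_M^{-1}$ intervals of length at most $R_M$. Lemma \ref{LEM:W}\,(ii) gives
\[
\|a\,\dt v_M\|_{L^2_I}\les R_M^{-\frac12}(MR_M)^{\frac14}M^{\frac12}N^{1-\sigma}\|a\|_{L^\infty_IL^2}\les N^{\frac74-\sigma}\|a\|_{L^\infty_IL^2}.
\]
Summing over $M$, we obtain
\begin{equation}\label{b3}
\|a\,\dt y\|_{L^2_I}\les N^{\frac74-\sigma}\log N\,\|a\|_{L^\infty_IL^2}.
\end{equation}
These bounds are unchanged if any factor is translated in space. They therefore persist when $P_{\le N}$ is applied to a factor.

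We expand $v^3=\sum_K\mathcal V_K$, where
\begin{equation}\label{exp1}
\mathcal V_K=v_{\le K}^3-v_{\le K/2}^3=v_K\big(v_{\le K}^2+v_{\le K}v_{\le K/2}+v_{\le K/2}^2\big).
\end{equation}
This term has frequencies at most $6K$. For $K\ge32$, we also write
\begin{equation}\label{exp2}
\mathcal V_K=3v_Kv_{\le K/32}^2+\mathcal R_K .
\end{equation}
The first term in \eqref{exp2} has frequencies at least $3K/8$. The remainder $\mathcal R_K$ is a sum of $O(1)$ terms $v_{K'}\cdot v_Kv_{\le L}$ with $K'\sim K$ and $L\le K$. For $K\gtrsim N$, \eqref{b2} shows that these terms satisfy
\begin{equation}\label{b4}
\|v_{K'}\|_{L^\infty_IL^2}\|v_Kv_{\le L}\|_{L^2_I}\les K^{\frac12-2\sigma-\delta}=K^{-5\delta}.
\end{equation}

\smallskip\noindent
\emph{Step 2: The stochastic terms.} We claim that there is $\Xi\ge1$, depending only on $s$, $T$, and the noise, such that
\begin{equation}\label{noise}
\|P_{\le L}\cN(t)\|_{L^2}\le\Xi\big(\cE(t)^{\frac12}\log L+L^{\frac12-2\delta}\big),\qquad L\ge N,\ t\in I .
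\end{equation}
Expand each factor $v$ as $y+\sum_{K>N}v_K$. Consider a term in which the factors of $v$ have frequencies $O(K)$. Only the frequencies $O(K+L)$ of the Wick power contribute to it, and by Lemma \ref{LEM:Psi}\,(i) this part is $O((K+L)^\delta)$ in $L^\infty$.

For $y^2\Psi$, we use Lemma \ref{LEM:Psi}\,(ii) instead, and get $O(\|y\|_{L^4}^2\log L)$. In the other terms of $v^2\Psi$, we place $y$ in $L^4$. We place $v_K$ in $L^4$ if $K\le L$ and in $L^2$ if $K>L$. By Bernstein's inequality, applied to $v_K$ or to $P_{\le L}$, each $v_K$ costs $\min(K,L)^{1/2}K^{-\sigma}$. Since $\delta<\sigma<\frac12$, the sum of these terms is
\[
O\big(L^{\delta+\frac12-\sigma}\cE^{\frac14}+L^{\delta+1-2\sigma}\big).
\]
The terms containing $\wick{\Psi^2}$ or $\wick{\Psi^3}$ are $O(L^\delta\cE^{1/4})$. Young's inequality and $\delta\le\frac1{12}$ give \eqref{noise}.

\smallskip\noindent
\emph{Step 3: Energy and flux.} We have $\Box y+y^3=\Gamma-P_{\le N}\cN$, where $\Gamma=y^3-P_{\le N}(v^3)$. We claim that
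\begin{equation}\label{comm}
\Big|\int_I\int_{\T^2}\chi\,\dt y\,\Gamma\,dx\,dt\Big|\les N^{2-2s}
\end{equation}
whenever $|\chi(t,x)|\le1$ and $\chi$ has spatial frequencies at most $N/100$.

Expand both cubes in $\Gamma$ by \eqref{exp1}. The terms with $K\le N/8$ cancel. To the others we apply \eqref{exp2}, and we write the outer projection $P_{\le N}$ as an average of translations. The first term of \eqref{exp2} contributes only if $K\sim N$. Because of the frequency support of $\chi$, it then pairs only with the pieces $\dt v_M$ for which $M\sim N$. By \eqref{b2}, its contribution is
\[
O\big(N^{\frac32-\sigma-\delta}N^{\frac12-\sigma-\delta}\big)=O(N^{2-2s}).
\]
By \eqref{b3} and \eqref{b4}, the terms $\mathcal R_K$ contribute $O(N^{\frac74-\sigma-5\delta}\log N)=O(N^{2-2s-\delta}\log N)$. This proves \eqref{comm}.

Take $\chi=\ind_{[0,t]}$ in \eqref{comm}, and use \eqref{noise} with $L=N$. Since $N\le N^{2-2s}$, we get
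\[
\cE(t)\le CN^{2-2s}+C_*\Xi\log N\int_0^t\cE(t'')\,dt'',
\]
where $C_*$ is an absolute constant. Choose $\tau_0$ so that $C_*\Xi\tau_0\le\delta$. This choice does not depend on the size of the solution. Gronwall's inequality gives
\begin{equation}\label{energy}
\sup_I\cE\les N^{2-2s+\delta}=N^{2-2\sigma-\delta}.
\end{equation}

For the flux, let $e=\frac12(\dt y)^2+\frac12|\nabla y|^2+\frac14y^4$. Then
\[
\dt e=\operatorname{div}(\dt y\nabla y)+\dt y\,(\Gamma-P_{\le N}\cN).
\]
Integrate this identity over the region $\{t\in I,\ |x-x_0|\le\rho\pm t\}$. On the lateral boundary, we have $e\pm\dt y\,\partial_ry\ge\frac14y^4$.

Fix a function $\psi\sim\jb x^{-10}$ on $\R^2$ whose Fourier transform is supported in the ball of radius $\frac1{100}$. For example, convolve $\jb x^{-10}$ with the square of a suitable real band-limited Schwartz function. Let $\psi^N=N^2\psi(N\cdot)$. Since $y$ has frequencies at most $2N$, we have $y^4\les\psi^N*y^4$. Averaging the integrated identity over the center $x_0$ against $\psi^N$, we obtain
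\[
\int_I\int_{|x-x_0|=\rho\pm t}y^4\,d\ell\,dt\les\jb\rho^2\sup_I\cE+\Big|\int_I\int_{\T^2}\chi\,\dt y\,(\Gamma-P_{\le N}\cN)\,dx\,dt\Big| .
\]
Here $\chi(t,\cdot)$ is the periodization of $\psi^N*\ind_{\{|x-x_0|\le\rho\pm t\}}$. It is $O(\jb\rho^2)$ and has frequencies at most $N/100$. By \eqref{noise}, \eqref{comm}, and \eqref{energy},
\begin{equation}\label{flux}
\|y\|_{\cF(I)}^4\les N^{2-2\sigma-\delta}\log N .
\end{equation}

\smallskip\noindent
\emph{Step 4: The frequency pieces.} Let $M\ge2$ and $J\subset I$ with $|J|\le R_M$. We apply Lemma~\ref{LEM:lin} with $F=-\cN$. Only the terms $\mathcal V_K$ with $K\ge M/8$ contribute, and for these $R_K\gtrsim R_M$.

If $K<8\bar M$, then $\bar K\sim\bar M$. We write each term of \eqref{exp1} as $v_{\le L}\cdot v_{\le L'}v_K$ with $L,L'\le K$. By \eqref{b1} and \eqref{b2},
\[
\|v_{\le L}\|_{W_M(J)}\|v_{\le L'}v_K\|_{L^2_J}\les(M/K)^{\frac12}\bar M^{1-\sigma-2\delta}.
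\]
If $K\ge8\bar M$, then $P_M\mathcal V_K=P_M\mathcal R_K$. By Lemma \ref{LEM:W}\,(ii) and \eqref{b4},
\[
\|v_{K'}\|_{W_M(J)}\|v_Kv_{\le L}\|_{L^2_J}\les M^{\frac34}K^{-5\delta}.
\]
We sum over $K$, noting that $\frac34=1-\sigma+2\delta$. Together with \eqref{noise} and \eqref{energy}, this shows that the Duhamel term contributes to $[v]_{M,J}$ at most a constant times
\begin{equation}\label{Duh}
\log\bar M\,\big(\bar M^{1-\sigma-2\delta}+N^{1-\sigma-\frac\delta2}\big)+\bar M^{\frac12-2\delta}.
\end{equation}

If $M\le N/2$, then $v_M=y_M$, and so $d_M(t)\les\cE(t)^{1/2}\les N^{1-\sigma-\delta/2}$ on $I$. This also settles the case $M=1$. If $M\ge N$, then $R_M=1$. We may therefore take $J=I$ and use $d_M(0)\les M^{1-\sigma-\delta}$. In all cases,
\[
\bar M^{\sigma-1}[v]_{M,J}\les N^{-\frac\delta2}\log N .
\]
Together with \eqref{flux}, this proves \eqref{improve} for large $N$.

\smallskip\noindent
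\emph{Step 5: Conclusion.} Fix a compact interval $I_0=[0,t_3]\subset[0,t_2)$. On $I_0$, we have $\Box v\in L^1_tH^{s-1}_x+L^{\tilde q}_tL^{\tilde r}_x$ with $\tilde q<2$. By \eqref{Str} and the definition of $W_M$, the operator
\[
F\mapsto a\int_Je^{\pm i(t-t')|\nabla|}P_MF(t')\,dt'
\]
maps each of these two spaces to $L^2_J$ with norm $O(M^{1-s}\|a\|_{W_M(J)})$. The Christ--Kiselev lemma \cite{CK} allows us to restrict the integral to $t'<t$, since the time exponents are less than $2$. Hence
\[
[v]_{M,J}\les d_M(\inf J)+o(1)M^{1-s}\qquad\text{as }|J|\to0,
\]
uniformly in $M$ and in $J\subset I_0$. Also $\|y\|_{\cF(J)}\to0$ as $|J|\to0$, because $y$ is bounded on $I_0$. It follows that, for all sufficiently small $h>0$ and all $t\in(0,t_3-h]$,
\[
\cQ([0,h])\le CN^{-\delta}+\tfrac12,\qquad \cQ([0,t+h])\le C\cQ([0,t])+\tfrac12,
\]
where $C$ is independent of $N$ and $I_0$. By \eqref{improve} and a finite induction, we get $\cQ(I_0)\le1$, with $N$ independent of $I_0$.

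Thus \eqref{energy} and \eqref{Duh} hold on all of $[0,t_2)$. The first bound controls the frequencies $M<N$. For $M\ge N$, the second gives
\[
M^{s-1}d_M(t)\les M^{s-1}d_M(0)+C(N)M^{-\delta}\log M .
\]
The right-hand side is square summable over dyadic $M$. Hence $\|\vec v(t)\|_{\cH^s}$ is bounded on $[0,t_2)$.
\end{proof}

\end{document}
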